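\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{fullpage}
\usepackage{tikz-cd}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\dD}{\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\nnn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
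\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[The von Neumann equation beyond the Ehrenfest time]{On the semiclassical limit of the von Neumann equation beyond the Ehrenfest time}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the semiclassical limit of the von Neumann equation on time intervals of length $\hbar^{-\delta}$. On a compact manifold of negative curvature, and for almost every small perturbation of the potential or of the metric, we prove that the observables of mixed states follow the Liouville equation on such intervals, with an error $O(\hbar^\delta)$. The perturbation depends neither on time nor on $\hbar$, and has any prescribed finite regularity. This follows from an error estimate which holds without any curvature assumption, and in which the usual exponential factor is replaced by a polynomial and a classical return term. As a consequence, the logarithmic rate of quantum ergodicity improves to a power, for almost every negatively curved metric in our model.
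\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:1}

A quantum particle of small wavelength is expected to obey classical mechanics, and numerical methods for the semiclassical regime rely on this principle. For mixed states, it means that the solution to the von Neumann equation
\begin{equation}
\label{vN}
i\,\hbar\,\partial_t\rho^\hbar\,=\,[H,\rho^\hbar]\,,\qquad \rho^\hbar(0)\,=\,\rho^\hbar_{\rm in}\,,
\end{equation}
is close to a solution to the Liouville equation when $\hbar\ll1$. Filbet and Golse \cite{FG1,FG2} write \eqref{vN} in Weyl's variables and discretize it with $N$ Hermite modes. By propagating weighted Sobolev norms, they prove a semiclassical error of order $e^{Ct}\hbar^2$, and a discretization error of order $e^{Ct}N^{1/2-p}$ which is uniform in $\hbar$. The first of these bounds carries no information after the Ehrenfest time, which is of order $\log(1/\hbar)$. The same restriction appears in the long time versions of Egorov's theorem \cite{BGP,BR}, unless the classical flow separates trajectories slowly, as in the integrable case.

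This is a severe restriction, since $\log(1/\hbar)$ is never large in practice. It cannot be removed by better regularity estimates, because the derivatives of the classical solution do grow exponentially when the flow is chaotic. The question is therefore whether \emph{observables} remain classical after the regularity has been lost. Hyperbolicity alone is not enough: along suitable sequences of $\hbar$, quantized hyperbolic automorphisms of the torus have a period of order $\log(1/\hbar)$ \cite{BDB}.

The same barrier limits our knowledge of stationary solutions. In negative curvature, Zelditch \cite{Zel} bounded the variance of the diagonal matrix elements of an observable by $C/\log(1/\hbar)$; see also \cite{Sch1} and the survey \cite{Non}. This bound can be sharp for quantized maps \cite{Sch2}. A power of $\hbar$ is expected for Laplacians, and is known in arithmetic situations such as \cite{LS}.

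Several ways around the Ehrenfest time have been explored. For open systems, the diffusion in the Lindblad equation restores the correspondence on polynomial time scales \cite{HRR,GZ}. On hyperbolic surfaces, certain Lagrangian states can be approximated for polynomial times by a sum of exponentially many waves \cite{Sch3}, but this does not control their interferences. Random perturbations of chaotic Hamiltonians are studied in \cite{ER,Riv,IV1,IV2,Moy}, and kinetic limits in weakly random media in \cite{EY,BKR}. In the latter two groups of works the perturbation depends on the small parameter and vanishes with it. We are not aware of an earlier proof of the semiclassical limit on a polynomial time scale for a fixed, autonomous Schr\"odinger operator whose classical flow is Anosov.

The goal of this paper is to prove such a result for almost every Hamiltonian in a natural family (Theorem \ref{th:main}). In Section \ref{sec:2}, we state the general error estimate from which it follows (Theorem \ref{th:gen}), and its consequences for arbitrary times and for eigenfunctions (Theorem \ref{th:QE}). Sections \ref{sec:3} and \ref{sec:4} compare the classical and the quantum dynamics with the same Markov chain, which proves Theorem \ref{th:gen}. Negative curvature is used only in Section \ref{sec:5}.

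\subsection{Quantum dynamics with a random Hamiltonian}
\label{sec:1.1}

Let $(M,g)$ be a smooth, compact, connected Riemannian manifold without boundary, of dimension $d\ge2$. Throughout, $k\ge2d+2$ is an integer depending only on $d$, which is fixed in Section \ref{sec:2.3}, and $\|\cdot\|_{k}$ is the $C^k$ norm.

For $j\ge j_0$, let $\ell_j:=2^{-j}$ and let $(x_{j,n})_{n\in\cN_j}$ be a maximal $\ell_j$-separated subset of $M$. Fix $\chi\in C^\infty_c(B(0,4);[0,1])$ with $\chi=1$ on $B(0,3)\subset\R^d$, and set $\chi_\alpha(x):=x^\alpha\chi(x)$. In normal coordinates centered at $x_{j,n}$, let $w_{j,n,\alpha}(x):=\chi_\alpha(x/\ell_j)$. We consider the random series
\begin{equation}
\label{def:W}
W_\omega\,:=\,\sum_{j\ge j_0}\sigma_j\sum_{n\in\cN_j}\ \sum_{|\alpha|\le2}\omega_{j,n,\alpha}\,w_{j,n,\alpha}\,,\qquad \sigma_j\,:=\,\ell_j^{\,\kappa_j}\,.
\end{equation}
The $\omega_{j,n,\alpha}$ are independent, with a common density in $C^1(\R)$ supported in $[-1,1]$. The sequence $(\kappa_j)$ is nondecreasing, with $\kappa_j\ge k+3$ and $\kappa_j=O(j)$. At each scale the supports have bounded overlap, so that $\|W_\omega\|_{k+2}\le C\,2^{-j_0}$ for every $\omega$. If $\kappa_j=\kappa$ is constant, then $W_\omega\in C^m$ for all $m<\kappa$. If $\kappa_j\to\infty$, then $W_\omega\in C^\infty$. We take $j_0$ so large that the above coordinates are well defined and $|W_\omega|\le1/2$.

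We treat two Hamiltonians on $L^2(M,\dD\!\vol_g)$ at the same time. The first one has a random \emph{potential}: given any real $V_0\in C^{k+2}(M)$,
\begin{equation}
\label{P}\tag{P}
H_\omega\,:=\,-\frac{\hbar^2}{2}\,\Delta_g+V_0+W_\omega\,,\qquad h_\omega(x,\xi)\,:=\,\frac12\,|\xi|_g^2+V_0(x)+W_\omega(x)\,.
\end{equation}
The second one is the Laplacian of the random \emph{metric} $g_\omega:=g/(1+W_\omega)$, conjugated so as to be self-adjoint on the same space:
\begin{equation}
\label{M}\tag{M}
H_\omega\,:=\,-\frac{\hbar^2}{2}\,(1+W_\omega)^{-d/4}\,\Delta_{g_\omega}\,(1+W_\omega)^{d/4}\,,\qquad h_\omega(x,\xi)\,:=\,\frac12\,(1+W_\omega(x))\,|\xi|_g^2\,.
\end{equation}
In both cases $h_\omega=h_0+W_\omega\,q$, with $q=1$ or $q=|\xi|_g^2/2$. The solution to \eqref{vN} with $H=H_\omega$ is
$$
\rho^\hbar(t)\,=\,U_\omega(t)\,\rho^\hbar_{\rm in}\,U_\omega(-t)\,,\qquad U_\omega(t)\,:=\,e^{-itH_\omega/\hbar}\,.
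$$
This evolution preserves the rescaled Hilbert--Schmidt norm
$$
\|\rho\|_\hbar\,:=\,(2\pi\hbar)^{-d/2}\,\|\rho\|_{\rm HS}\,.
$$
In the Euclidean case, this is the $L^2$ norm of the Wigner function or, up to a constant, the $L^2$ norm in Weyl's variables used in \cite{FG2}.

We quantize a compactly supported function $b$ on $T^*M$ by
\begin{equation}
\label{def:Op}
\Op(b)\psi(x)\,:=\,\sum_{\nu}\frac{\beta_\nu(x)}{(2\pi\hbar)^d}\iint e^{i(x-y)\cdot\xi/\hbar}\,b(x,\xi)\,\beta'_\nu(y)\,\psi(y)\,\dD y\,\dD\xi\,.
\end{equation}
Here $(\beta_\nu)$ is a finite partition of unity, and $\beta'_\nu$ is supported in a chart and equals $1$ near $\supp\beta_\nu$. Weyl's quantization differs from \eqref{def:Op} by $O(\hbar)$, so that our theorems apply to it as well.

\subsection{Semiclassical limit}
\label{sec:1.2}

Let $X_\omega$ be the Hamiltonian vector field of $h_\omega$, let $\varphi^t_\omega$ be its flow, and let $x_\omega(t;z)\in M$ be the position of $\varphi^t_\omega(z)$. The solution to the Liouville equation
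\begin{equation}
\label{eq:L}
\partial_tf+X_\omega f\,=\,0\,,\qquad f(0)\,=\,f_{\rm in}\,,
\end{equation}
is $f(t)=f_{\rm in}\circ\varphi_\omega^{-t}$. We denote the Liouville measure on $T^*M$ by $\dD z$ or $\vol$.

We work at energies above the potential. Fix two compact intervals $I$ and $I'$, with $I$ in the interior of $I'$, such that
\begin{equation}
\label{hyp:I}
\min I'\,>\,\sup_{\omega,x}\,(V_0+W_\omega)(x)\ \text{ in case \eqref{P}}\,,\qquad \min I'\,>\,0\ \text{ in case \eqref{M}}\,.
\end{equation}
The trajectories of energy $E\in I'$ are reparametrized geodesics of the Jacobi metric $g_{\omega,E}$, which is $2(E-V_0-W_\omega)\,g$ in case \eqref{P} and $2E\,g_\omega$ in case \eqref{M}. Consider the assumption
\begin{equation}
\label{hyp:K}
g_{\omega,E}\ \text{ has negative sectional curvature for all } E\in I'\,.
\end{equation}
It holds for every $\omega$ if $g$ has negative curvature, $j_0$ is large and, in case \eqref{P}, $V_0$ is small in $C^2$. Our first main result is the following.

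\begin{theorem}
\label{th:main}
Consider either \eqref{P} or \eqref{M}, with $\kappa_j=\kappa$ constant. There exists $\delta>0$, depending only on $d$ and $\kappa$, with the following property. For almost every $\omega$ satisfying \eqref{hyp:K}, there is a constant $C_\omega$ such that the solutions to \eqref{vN} and \eqref{eq:L} satisfy
$$
\sup_{|t|\le\hbar^{-\delta}}\left|\Tr\big(\Op(a)\rho^\hbar(t)\big)-\int a\,f(t)\,\dD z\right|\,\le\,C_\omega\,\|a\|_k\left(\big\|\rho^\hbar_{\rm in}-(2\pi\hbar)^d\Op(f_{\rm in})\big\|_\hbar+\hbar^\delta\,\|f_{\rm in}\|_k\right)
$$
for all $\hbar\in(0,1]$, all Hilbert--Schmidt operators $\rho^\hbar_{\rm in}$, and all real $a,f_{\rm in}\in C^k$ supported in $h_\omega^{-1}(I)$.
\end{theorem}

The sample $\omega$ is drawn once and for all, and no average over $\omega$ appears in the conclusion. The system is closed, and the quantum solution is compared with the classical solution for the same Hamiltonian. For $C^\infty$ perturbations, for instance with $\kappa_j=k+3+\log j$, the proof gives the same statement for small $\hbar$ with $\delta=c/\log\log(1/\hbar)$. The corresponding time still exceeds every power of the Ehrenfest time.

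\section{Long time error estimates}
\label{sec:2}

\subsection{General Hamiltonians}
\label{sec:2.1}

The mechanism behind Theorem \ref{th:main} uses neither hyperbolicity nor ergodicity. It requires that trajectories seldom come back very close to their starting point. We measure this by
\begin{equation}
\label{def:R}
\cR_\omega(r,T)\,:=\,\frac1r\int_0^T\min(t,1)\,\vol\big\{z\in h_\omega^{-1}(I')\,:\,\dist\big(x_\omega(t;z),x_\omega(0;z)\big)\le r\big\}\,\dD t\,.
\end{equation}
A passage through a ball of radius $r$ lasts a time of order $r$. Thus $\cR_\omega(r,T)$ is essentially the mean number of returns within distance $r$ before time $T$.

Set $L:=28(k+1)$. For $0<\hbar\le\sigma_{j_0}^L$, we define a length $\ell(\hbar)$ by
\begin{equation}
\label{def:l}
\ell(\hbar)\,:=\,\ell_j\qquad\text{if}\quad \sigma_{j+1}^L<\hbar\le\sigma_j^L\,.
\end{equation}
When $\kappa_j=\kappa$, we have $\hbar^{1/(\kappa L)}\le\ell(\hbar)\le2\,\hbar^{1/(\kappa L)}$.

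\begin{theorem}
\label{th:gen}
Consider either \eqref{P} or \eqref{M} on an arbitrary $(M,g)$, and assume \eqref{hyp:I}. For almost every $\omega$, there is a constant $C_\omega$ such that
$$
\sup_{|t|\le T}\left|\Tr\big(\Op(a)\rho^\hbar(t)\big)-\int a\,f(t)\,\dD z\right|\,\le\,C_\omega\,\|a\|_k\left(\big\|\rho^\hbar_{\rm in}-(2\pi\hbar)^d\Op(f_{\rm in})\big\|_\hbar+\cE\,\|f_{\rm in}\|_k\right)
$$
for all $T\ge1$, all $0<\hbar\le\sigma_{j_0}^L$, and all $\rho^\hbar_{\rm in}$, $a$, $f_{\rm in}$ as in Theorem \ref{th:main}. Here, with $\ell=\ell(\hbar)$,
$$
\cE\,:=\,T^2\,|\log\ell|^2\left(\cR_\omega(26\,\ell,2T)^{1/2}+\ell^{1/(8d)}\right).
$$
\end{theorem}

No Lyapunov exponent appears in this estimate. In particular, the semiclassical limit holds on a polynomial time scale for almost every $\omega$ such that $\cR_\omega(r,T)\le C\,T^{A}\,r^{\gamma}$ for some $A,\gamma>0$, when $\kappa_j$ is constant. This implication is valid on a flat torus, and for mixed phase spaces. We shall verify its hypothesis under \eqref{hyp:K}.

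\subsection{Arbitrary times and stationary solutions}
\label{sec:2.2}

Since $H_\omega$ has discrete spectrum, $\rho^\hbar(t)$ is almost periodic. Hence Theorem \ref{th:main} cannot hold for all times. It does have a consequence for all times in the mean square sense. Let $\bar a(E)$ be the average of $a$ on $\{h_\omega=E\}$ for the normalized Liouville measure.

\begin{theorem}
\label{th:QE}
Consider \eqref{M}, with $\kappa_j=\kappa$ constant. There is $\delta>0$ such that the following holds for almost every $\omega$ for which $g_\omega$ has negative curvature. Let $\hbar\in(0,1]$, and let $a\in C^k$ be real and supported in $h_\omega^{-1}(I)$.
\begin{itemize}
\item[$(i)$] For every Hilbert--Schmidt operator $\rho^\hbar_{\rm in}$, every $t_0\in\R$ and every $T\ge1$,
$$
\frac1T\int_{t_0}^{t_0+T}\left|\Tr\big(\Op(a)\rho^\hbar(t)\big)-\Tr\big(\bar a(H_\omega)\rho^\hbar_{\rm in}\big)\right|^2\dD t\,\le\,C_\omega\left(\frac1T+\hbar^\delta\right)\|a\|_k^2\,\|\rho^\hbar_{\rm in}\|_\hbar^2\,.
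$$
\item[$(ii)$] For every orthonormal basis $(\psi_n)$ such that $H_\omega\psi_n=E_n\psi_n$,
$$
\hbar^d\sum_n\big|\langle\Op(a)\psi_n,\psi_n\rangle-\bar a(E_n)\big|^2\,\le\,C_\omega\,\hbar^\delta\,\|a\|_k^2\,.
$$
\item[$(iii)$] In particular, if $(e_n)$ is an orthonormal basis of $L^2(M,g_\omega)$ with $-\Delta_{g_\omega}e_n=\lambda_n^2e_n$, and if $\phi\in C^k(M)$ has mean zero for $g_\omega$, then for all $\lambda\ge1$,
$$
\lambda^{-d}\sum_{\lambda\le\lambda_n\le2\lambda}\left|\int_M\phi\,|e_n|^2\,\dD\!\vol_{g_\omega}\right|^2\,\le\,C_\omega\,\lambda^{-\delta}\,\|\phi\|_k^2\,.
$$
\end{itemize}
\end{theorem}

Statements $(ii)$ and $(iii)$ replace the logarithm in Zelditch's bound by a power.

Let us describe the proof of Theorem \ref{th:gen}. We select a sparse set of bumps of size $\ell(\hbar)$ in \eqref{def:W}, which we call scatterers, and we freeze all the other coefficients. The scatterers are very weak, but much stronger than the quantum corrections. As long as the particle meets only new scatterers, they act on it as independent kicks. The resulting Markov chain propagates Lipschitz regularity with \emph{linear} growth in time. We then compare the two dynamics according to the following diagram.
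$$
\begin{tikzcd}[column sep=6em,row sep=3.5em]
\text{von Neumann}\arrow[rr,dashed,"\text{Theorem \ref{th:gen}}"]\arrow[d,"\text{Lemma \ref{lem:diff}}"'] & & \text{Liouville}\arrow[d,"\text{Lemma \ref{lem:diff}}"]\\
\text{its average}\arrow[r,"\text{Proposition \ref{prop:q}}"] & \text{Markov chain} & \text{its average}\arrow[l,"\text{Proposition \ref{prop:cl}}"']
\end{tikzcd}
$$
The main difficulty is that, after the Ehrenfest time, a quantum particle has no trajectory which would tell us the scatterers it has met. We read this information from the dependence of the state on the random coefficients, through the Hoeffding decomposition. The quantum dynamics is then approximated only over single time steps of fixed length.

Some of these ideas have precedents. Stopping a particle at its first self-intersection is the method of Kesten and Papanicolaou \cite{KP}. Erd\H os and Yau \cite{EY} stop a quantum expansion and bound the remainder by unitarity. The record of visited sites is close in spirit to Zhandry's recording of quantum queries \cite{Zha}. The regularity of the chain comes from an integration by parts of Malliavin type.

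\subsection{Preliminary results}
\label{sec:2.3}

Let $\cK$ be a compact neighborhood of $\bigcup_\omega h_\omega^{-1}(I')$, and set $\nnn{A}:=\|A\|+(2\pi\hbar)^{d/2}\|A\|_{\rm HS}$. We use the following standard estimates of semiclassical analysis \cite{DS,Zw}. For real $b,b'$ supported in a fixed compact set, and $F$ supported in $I$,
\begin{gather}
\label{Q1}
(2\pi\hbar)^{d/2}\|\Op(b)\|_{\rm HS}\le C\|b\|_{L^2}\,,\qquad \|\Op(b)\|\le C\|b\|_\infty+C\hbar^{1/2}\|b\|_k\,,\\
\label{Q2}
\nnn{\Op(b)^*-\Op(b)}\le C\hbar\,\|b\|_k\,,\qquad \Op(b)+\Op(b)^*\ge-C\hbar\,\|b\|_k\quad\text{if } b\ge0\,,\\
\label{Q3}
\nnn{\Op(b)\Op(b')-\Op(bb')}+\Big|(2\pi\hbar)^d\Tr\big(\Op(b)\Op(b')\big)-\int bb'\,\dD z\Big|\le C\hbar\,\|b\|_k\|b'\|_k\,,\\
\label{Q4}
\Big\|\frac i\hbar[H_\omega,\Op(b)]-\Op(X_\omega b)\Big\|\le C\hbar\,\|b\|_k\,,\qquad \nnn{F(H_\omega)-\Op(F\circ h_\omega)}\le C\hbar\,\|F\|_k\,.
\end{gather}
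Each of them involves only a finite number of derivatives of the symbols and of the coefficients of $H_\omega$, and this number depends only on $d$. We fix $k\ge2d+2$ larger than these numbers, so that the constants are uniform in $\omega$.

Until the end of Section \ref{sec:4}, $j$ is large, $\sigma_{j+1}^L<\hbar\le\sigma_j^L$, and
\begin{equation}
\label{param}
\ell:=\ell_j\,,\qquad \sigma:=\sigma_j\le\ell^{2d+5}\,,\qquad \eps:=\sigma^{14}\,,\qquad\text{so that}\quad \hbar\le\eps^{2k+2}\,.
\end{equation}
The constants $c,C$ do not depend on $j$, $\hbar$ or $\omega$. By \eqref{hyp:I}, velocities are bounded from below. Accelerations are bounded, so we can fix a time step $\tau\in(0,1]$ such that all trajectories with energy in $I'$ satisfy
\begin{equation}
\label{speed}
c\,|s-s'|\,\le\,\dist\big(x_\omega(s;z),x_\omega(s';z)\big)\,\le\,C\,|s-s'|\qquad\text{for } |s-s'|\le\tau\,.
\end{equation}

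We need to quantize symbols which are only Lipschitz continuous. Fix a Riemannian metric on $T^*M$ and set $[b]:=\|b\|_\infty+\Lip(b)$. Let $b^\eps$ be the regularization of $b$ at scale $\eps$, obtained with a partition of unity and a nonnegative mollifier. We define the self-adjoint operator
$$
\wh b\,:=\,\tfrac12\big(\Op(b^\eps)+\Op(b^\eps)^*\big)\,.
$$

\begin{lemma}
\label{lem:calc}
Let $b,b'$ be real Lipschitz functions supported in $\cK$.
\begin{itemize}
\item[$(i)$] We have $\nnn{\wh b}\le C\|b\|_\infty$. If $b\ge0$, then $\wh b\ge-C\eps\|b\|_\infty$.
\item[$(ii)$] We have $\nnn{\wh b\,\wh{b'}-\wh{bb'}}+\big|(2\pi\hbar)^d\Tr(\wh b\,\wh{b'})-\int bb'\,\dD z\big|\le C\eps\,[b]\,[b']$.
\item[$(iii)$] Let $|t|\le\tau$. Assume that $W_{\omega'}=W_\omega$ within distance $\ell$ of $x_\omega(s;z)$, for all $z\in\supp b$ and all $s$ between $0$ and $t$. Then
$$
\big\|\wh{b\circ\varphi_\omega^{-t}}\;U_\omega(t)-U_{\omega'}(t)\,\wh b\,\big\|\le C\eps\,[b]\,,\qquad \big\|\big(U_\omega(t)-U_{\omega'}(t)\big)\,\wh b\,\big\|\le C\eps\,[b]\,.
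$$
\end{itemize}
\end{lemma}

\begin{proof}
We have $\|b^\eps-b\|_\infty\le C\eps[b]$ and $\|b^\eps\|_k\le C\eps^{-k}\|b\|_\infty$, while $\hbar^{1/2}\eps^{-k}\le\eps$. Hence $(i)$ and $(ii)$ follow from \eqref{Q1}--\eqref{Q3}, where \eqref{Q1} is also applied to $b^\eps b'^\eps-(bb')^\eps$.

For $(iii)$, let $b_s:=b^\eps\circ\varphi_\omega^{-s}$, so that $\|b_s\|_k\le C\eps^{-k}\|b\|_\infty$. By \eqref{def:Op}, the functions in the range of $\Op(b_s)$ are supported in the projection of $\supp b_s$. The differential operators $H_\omega$ and $H_{\omega'}$ coincide near this set, so that $H_{\omega'}\Op(b_s)=H_\omega\Op(b_s)$. Therefore
$$
\frac{\dD}{\dD s}\,U_{\omega'}(-s)\Op(b_s)U_\omega(s)\,=\,U_{\omega'}(-s)\Big(\frac i\hbar[H_\omega,\Op(b_s)]-\Op(X_\omega b_s)\Big)U_\omega(s)\,,
$$
which is $O(\eps[b])$ by \eqref{Q4}. We integrate, and use $\|b_t-(b\circ\varphi_\omega^{-t})^\eps\|_\infty\le C\eps[b]$ together with \eqref{Q1}--\eqref{Q2}. This gives the first inequality. The second one follows by subtracting the case $\omega'=\omega$.
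\end{proof}

\section{Analysis of the classical model}
\label{sec:3}

In this section we introduce the scatterers and the Markov chain, and we compare the latter with the Liouville equation.

\subsection{Sparse scatterers}
\label{sec:3.1}

Write $x_n:=x_{j,n}$ and $\omega_n:=(\omega_{j,n,\alpha})_{|\alpha|\le2}$. Given $\cC\subset\cN_j$, we call the variables $(\omega_n)_{n\in\cC}$ \emph{active}. All other coefficients in \eqref{def:W}, at all scales, are \emph{frozen}. The symbol $\E$ denotes the expectation over the active variables only. Let $h_*$, $\varphi_*^t$ and $x_*(t;z)$ be the Hamiltonian, the flow and the position obtained when the active variables are set to zero. For all values of the active variables, Gronwall's inequality gives, on $\cK$,
\begin{equation}
\label{close}
|h_\omega-h_*|\le C\sigma\,,\qquad \dist(\varphi_\omega^s,\varphi_*^s)\le C\sigma/\ell\ll\ell\quad\text{for } |s|\le\tau\,.
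\end{equation}

Fix $e_0>0$ such that $I+[-11e_0,11e_0]\subset I'$. For $m\le10$, let
$$
\Sigma_m\,:=\,h_*^{-1}\big(I+[-me_0,me_0]\big)\,,
$$
and let $\cL_m$ be the space of real Lipschitz functions supported in $\Sigma_m$. For $m\le 9$, fix $\eta_m\in\cL_{m+1}$ with values in $[0,1]$, equal to $1$ on $\Sigma_m$, and with $[\eta_m]\le C$. For $n\in\cC$, we set
$$
D_n(z):=\min_{0\le s\le\tau}\dist\big(x_*(s;z),x_n\big)\,,\qquad K(z):=\{n\in\cC\,:\,D_n(z)<11\ell\}\,.
$$
The functions $D_n$ are uniformly Lipschitz on $\cK$. Since the bumps at $x_n$ are supported in $B(x_n,4\ell)$, it follows from \eqref{close} that
\begin{equation}
\label{local}
\varphi_\omega^\tau(z)\ \text{ depends only on those active variables $\omega_n$ for which } D_n(z)\le5\ell\,.
\end{equation}
Let $\vartheta_n$ be the function which equals $1$ for $D_n\le10\ell$, vanishes for $D_n\ge11\ell$, and is affine in $D_n$ in between. We shall also use that, for every $\omega$,
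\begin{equation}
\label{tube}
\vol\big\{z\in h_\omega^{-1}(I')\,:\,\dist(x_\omega(s;z),x_n)\le12\ell\ \text{ for some } s\in[0,\tau]\big\}\,\le\,C\,\ell^{d-1}\,.
\end{equation}
Indeed, such a trajectory spends a time at least $c\ell$ in $B(x_n,13\ell)$, and the flow preserves the volume.

We say that $\cC$ is \emph{admissible} if, for a fixed large constant $C_0$,
\begin{itemize}
\item[(A1)] for every $z\in\Sigma_{10}$, there are $n\in\cC$ and $s_0\in[\tau/3,2\tau/3]$ with $\dist(x_*(s_0;z),x_n)\le2\ell$;
\item[(A2)] $\#K(z)\le C_0\,j^2$ for every $z\in\Sigma_{10}$;
\item[(A3)] $\#\cC\le C_0\,j^2\ell^{1-d}$.
\end{itemize}
Finally, the trajectories which meet a scatterer in two different time steps are measured by
$$
p_J\,:=\,\vol\big\{z\in\Sigma_2\,:\,\text{the sets } K(\varphi_\omega^{i\tau}(z)),\ 0\le i\le J,\ \text{are not pairwise disjoint}\big\}\,.
$$

\begin{lemma}
\label{lem:thin}
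Fix $\omega$, and put each $n\in\cN_j$ in $\cC$ independently with probability $j^2\ell$. For large $j$, the set $\cC$ is admissible with probability at least $9/10$. Moreover, for $J\ge1$, the mean of $p_J$ over $\cC$ is at most $C\,j^2J\,\cR_\omega(26\ell,(J+1)\tau)$.
\end{lemma}

\begin{proof}
Take an $\ell^2$-net of $h_\omega^{-1}(I')$ with $O(\ell^{-4d})$ points, and let $z$ be one of them. The balls $B(x_n,\ell)$ cover $M$. By \eqref{speed}, at least $c/\ell$ of the points $x_n$ are within distance $\ell$ of $x_\omega([\tau/3,2\tau/3];z)$, and at most $C/\ell$ are within distance $12\ell$ of $x_\omega([0,\tau];z)$. By Chernoff's bound, outside an event of probability $O(e^{-cj^2})$, the set $\cC$ contains at least one index of the first kind and at most $C_0j^2$ of the second kind. A union bound over the net and \eqref{close} give (A1) and (A2). Property (A3) follows from Markov's inequality and $\#\cN_j\le C\ell^{-d}$.

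Next, let $i<m$ and suppose that $n\in K(\varphi_\omega^{i\tau}z)\cap K(\varphi_\omega^{m\tau}z)$. Then $x_\omega(\cdot\,;z)$ spends a time at least $c\ell$ in $B(x_n,13\ell)$ during each of the intervals $[i\tau,(i+1)\tau]$ and $[m\tau,(m+1)\tau]$. The latter property does not involve $\cC$. By bounded overlap, the number of $n\in\cN_j$ which have it is at most
$$
\frac{C}{\ell^2}\int_{i\tau}^{(i+1)\tau}\!\!\int_{m\tau}^{(m+1)\tau}\mathbf 1\big\{\dist(x_\omega(s;z),x_\omega(s';z))\le26\ell\big\}\,\dD s'\,\dD s\,.
$$
We multiply by $j^2\ell$, sum over $0\le i<m\le J$, and integrate over the invariant set $h_\omega^{-1}(I')$. After this integration, the integrand depends only on $t=s'-s$. For a given $t$, the relevant values of $s$ have measure at most $J\min(t,1)$. The claim now follows from \eqref{def:R}.
\end{proof}

\subsection{Propagation of regularity for the Markov chain}
\label{sec:3.2}

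If the active variables were drawn afresh at each time step, we would obtain a Markov chain $(Z_i)_{i\ge0}$ with transition operator
$$
Pb(z)\,:=\,\E\,b\big(\varphi_\omega^\tau(z)\big)\,.
$$
By \eqref{close}, one step changes $h_*$ by at most $C\sigma$. Hence
\begin{equation}
\label{energy}
|h_*(Z_i)-h_*(Z_0)|\,\le\,C\sigma/\ell\,\le\,e_0/2\qquad\text{for } i\le1/\ell\,.
\end{equation}
The next result takes the place of the exponential regularity estimates of \cite{FG2}.

\begin{proposition}
\label{prop:reg}
Let $\cC$ be admissible, and let $b\in\cL_m$ with $m\le8$. Then, for all $0\le i\le1/\ell$,
$$
P^ib\in\cL_{m+1}\qquad\text{and}\qquad [P^ib]\,\le\,\sigma^{-5}\,[b]\,.
$$
\end{proposition}

\begin{proof}
One scatterer can move the endpoint of a trajectory in any direction tangent to the energy surface. The derivatives in these directions are therefore removed by an integration by parts in $\omega_n$, and the remaining derivative is essentially not amplified. The details are in Appendix \ref{appA}.
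\end{proof}

\subsection{Comparison with the Liouville equation}
\label{sec:3.3}

We write initial densities as squares, which will be convenient in the quantum case. In what follows,
\begin{equation}
\label{data}
a,u\in\cL_2\,,\qquad [a]+[u]\le C\,,\qquad 1\le J\le1/\ell\,,
\end{equation}
and we set
$$
F_{\rm cl}\,:=\,\int(a\circ\varphi_\omega^{J\tau})\,u^2\,\dD z\,,\qquad \bar p\,:=\,\E\,p_J\,.
$$

\begin{proposition}
\label{prop:cl}
If $\cC$ is admissible, then
\begin{equation}
\label{cl1}
\Big|\E F_{\rm cl}-\int u^2\,P^Ja\,\dD z\Big|\,\le\,C\,\bar p
\end{equation}
and
\begin{equation}
\label{cl2}
\sum_{n\in\cC}\ \sum_{0\le i<m\le J}\int_{\Sigma_2}P^i\big(\vartheta_n\,P^{m-i}\vartheta_n\big)\,\dD z\,\le\,C\,j^2J^2\,\bar p\,.
\end{equation}
\end{proposition}

\begin{proof}
Fix $z\in\Sigma_2$ and let $z_i:=\varphi_\omega^{i\tau}(z)$. We reveal the active variables successively: at step $i$ we reveal those indexed by $K(z_i)$, which determine $z_{i+1}$ by \eqref{local}. Conditionally on the previous steps, the variables not yet revealed are independent and have their original law. Hence, if $K(z_i)$ is disjoint from $K(z_0),\dots,K(z_{i-1})$, the conditional law of $z_{i+1}$ is given by $P$.

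It follows that $(z_i)$ and the chain $(Z_i)$ started at $z$ have the same law, when both are stopped at the first index at which this disjointness fails. The probability that this index is at most $J$, integrated over $z\in\Sigma_2$, is $\bar p$. This proves \eqref{cl1}. The left-hand side of \eqref{cl2} is the integral over $\Sigma_2$ of the expectation of $\sum_n\sum_{i<m}\vartheta_n(Z_i)\vartheta_n(Z_m)$. This sum vanishes if the disjointness holds up to index $J$. It is always at most $C_0j^2J^2$, by (A2) and \eqref{energy}.
\end{proof}

\section{Analysis of the von Neumann equation}
\label{sec:4}

We now prove the quantum counterpart of \eqref{cl1}. Under \eqref{data}, the quantity of interest is
$$
F_\hbar\,:=\,(2\pi\hbar)^d\,\Tr\big(\wh a\;U_\omega(J\tau)\,\wh u^{\,2}\,U_\omega(-J\tau)\big)\,.
$$

\subsection{One time step}
\label{sec:4.1}

Let $\cH$ be the Hilbert space of square integrable functions of the active variables, with values in the Hilbert--Schmidt operators on $L^2(M)$. Its inner product is
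$$
\langle\Phi,\Psi\rangle\,:=\,(2\pi\hbar)^d\;\E\Tr(\Phi\Psi^*)\,.
$$
An operator on $L^2(M)$, possibly depending on $\omega$, acts on $\cH$ by left multiplication. In particular, $U:=U_\omega(\tau)$ is unitary on $\cH$, and
\begin{equation}
\label{EF}
\E F_\hbar\,=\,\big\langle\wh a\,U^J\wh u\,,\,U^J\wh u\big\rangle\,.
\end{equation}

For $n\in\cC$, let $\E_n$ be the average over $\omega_n$, and let $N_n:=1-\E_n$. These are commuting orthogonal projections on $\cH$, and they commute with every operator on $L^2(M)$ which does not depend on $\omega_n$. The projections
$$
Q_S\,:=\,\prod_{n\in S}N_n\prod_{n\in\cC\setminus S}\E_n\,,\qquad S\subset\cC\,,
$$
are mutually orthogonal and their sum is the identity. One should think of $S$ as the set of scatterers which have already been met. With $\eta:=\eta_5$, we define
$$
\gamma_S\,:=\,\eta\,\Big(1-\max_{n\in S}\vartheta_n\Big)\,,\qquad \gamma_\emptyset\,:=\,\eta\,,\qquad G\,:=\,\sum_{S\subset\cC}\wh{\gamma_S}\;Q_S\,.
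$$
The self-adjoint operator $G$ removes the part of a state which is about to meet a scatterer on which it already depends. It commutes with each $N_n$.

The norm of an operator $\sum_SA_SQ_S$, where the $A_S$ do not depend on the active variables, is $\max_S\|A_S\|$. Moreover $[\gamma_S]\le C/\ell$ uniformly in $S$. Hence Lemma \ref{lem:calc} applies to such sums with no loss due to the number of terms. In particular, since $\gamma_S-\gamma_S^2\ge0$,
\begin{equation}
\label{G}
G-G^2\,\ge\,-C\eps\ell^{-2}\,,\qquad\text{and therefore}\quad \|G\|\,\le\,1+C\eps\ell^{-2}\,.
\end{equation}

\begin{lemma}
\label{lem:step}
Let $b\in\cL_9$. Then, as operators on $\cH$,
\begin{equation}
\label{step1}
\Big\|\,G\,U^*\,\wh b\,U\,G-\sum_{S}\wh{\gamma_S^2\,Pb}\;Q_S\Big\|\,\le\,C\eps\,\ell^{-2d-2}\,[b]\,.
\end{equation}
If moreover $b\ge0$, then for every $n\in\cC$,
\begin{equation}
\label{step2}
G\,U^*\,\wh b\,N_n\,U\,G\,\le\,\wh{Pb}\;N_n+\wh{\vartheta_n\,Pb}+C\eps\,\ell^{-2d-3}\,[b]\,.
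\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:calc}$(iii)$ with $\omega'=\omega$, we have $U^*\,\wh b\,U=\wh{b\circ\varphi_\omega^\tau}+O(\eps[b])$. Take a partition of unity $(\zeta_\nu)$ on $\Sigma_{10}$ with $O(\ell^{-2d})$ elements, and functions $\zeta'_\nu$ equal to $1$ on $\supp\zeta_\nu$. We require that $[\zeta_\nu]+[\zeta'_\nu]\le C/\ell$, that these functions take values in $[0,1]$, and that every $D_n$ varies by at most $\ell$ on $\supp\zeta'_\nu$. Then
$$
b\circ\varphi_\omega^\tau-Pb\,=\,\sum_\nu c_\nu\,,\qquad c_\nu\,:=\,\zeta_\nu\,\big(b\circ\varphi_\omega^\tau-Pb\big)\,.
$$
Let $K_\nu$ be the set of $n\in\cC$ such that $D_n\le5\ell$ somewhere on $\supp\zeta'_\nu$, and let $\Pi_\nu:=\prod_{n\in K_\nu}\E_n$. By \eqref{local}, the function $c_\nu$ depends only on the variables indexed by $K_\nu$, and its mean is zero. Since the quantization is linear,
\begin{equation}
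\label{zero}
\Pi_\nu\,\wh{c_\nu}\,\Pi_\nu\,=\,0\,.
\end{equation}
On the other hand, $\vartheta_n=1$ on $\supp\zeta'_\nu$ for $n\in K_\nu$. Hence $\zeta'_\nu\gamma_S=0$ whenever $S$ meets $K_\nu$. The sum of the corresponding $Q_S$ is $1-\Pi_\nu$, so that Lemma \ref{lem:calc}$(ii)$ gives
$$
\wh{\zeta'_\nu}\,G\,=\,\Pi_\nu\,\wh{\zeta'_\nu}\,G+O(\eps\ell^{-2})\,,\qquad \wh{c_\nu}\,=\,\wh{\zeta'_\nu}\,\wh{c_\nu}\,\wh{\zeta'_\nu}+O(\eps\ell^{-2}[b])\,.
$$
With \eqref{zero}, this yields $G\,\wh{c_\nu}\,G=O(\eps\ell^{-2}[b])$. Summing over $\nu$, we find
$$
G\,U^*\,\wh b\,U\,G\,=\,G\,\wh{Pb}\,G+O(\eps\ell^{-2d-2}[b])\,.
$$
Since $[Pb]\le C[b]$, estimate \eqref{step1} follows from Lemma \ref{lem:calc}$(ii)$.

To prove \eqref{step2}, we distinguish the trajectories which have just passed near $x_n$. Let $\vartheta'_n$ equal $1$ where $D_n\circ\varphi_*^{-\tau}\le7\ell$, vanish where $D_n\circ\varphi_*^{-\tau}\ge8\ell$, and be affine in this quantity in between. By \eqref{close}, $\vartheta'_n\circ\varphi_\omega^\tau\le\vartheta_n$ on $\Sigma_{10}$. Write $b=b_1+b_2$ with $b_1:=\vartheta'_nb$, so that $[b_1]+[b_2]\le C[b]/\ell$.

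For the first part, $\wh{b_1}$ commutes with $N_n$, and Lemma \ref{lem:calc}$(i)$ gives $\wh{b_1}N_n\le\wh{b_1}+C\eps[b]$. We apply \eqref{step1} and use $\gamma_S^2Pb_1\le\vartheta_nPb$ to obtain
$$
G\,U^*\,\wh{b_1}\,N_n\,U\,G\,\le\,\wh{\vartheta_nPb}+C\eps\ell^{-2d-3}[b]\,.
$$

For the second part, let $\omega'$ be obtained from $\omega$ by setting $\omega_n=0$. The backward trajectories issued from $\supp b_2$ stay at distance at least $6\ell$ from $x_n$ during the time $\tau$. Lemma \ref{lem:calc}$(iii)$ with $t=-\tau$ gives, after taking adjoints,
$$
\wh{b_2}\,U\,=\,\wh{b_2}\,U_{\omega'}(\tau)+O(\eps[b_2])\,.
$$
The first operator on the right-hand side commutes with $N_n$. Therefore
$$
U^*\,\wh{b_2}\,N_n\,U\,=\,U^*N_n\,\wh{b_2}\,U\,=\,U^*\,\wh{b_2}\,U\,N_n+O(\eps[b_2])\,.
$$
Since $N_n$ commutes with $G$, we deduce from \eqref{step1} and $\gamma_S^2Pb_2\le Pb$ that
$$
G\,U^*\,\wh{b_2}\,N_n\,U\,G\,=\,\sum_{S\ni n}\wh{\gamma_S^2Pb_2}\;Q_S+O(\eps\ell^{-2d-3}[b])\,\le\,\wh{Pb}\,N_n+C\eps\ell^{-2d-3}[b]\,.
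$$
Adding the two parts gives \eqref{step2}.
\end{proof}

\subsection{Comparison with the Markov chain}
\label{sec:4.2}

We now iterate Lemma \ref{lem:step}. Because $G$ is inserted at every step, the errors add up and are not amplified.

\begin{proposition}
\label{prop:q}
If $\cC$ is admissible and \eqref{data} holds, then
$$
\Big|\E F_\hbar-\int u^2\,P^Ja\,\dD z\Big|\,\le\,C\,\big(j^2J^3\,\bar p+J\sigma\big)^{1/2}\,.
$$
\end{proposition}

\begin{proof}
Define $\Phi_0:=\wh u$ and $\Phi_{i+1}:=U\,G\,\Phi_i$. By \eqref{G}, $\|\Phi_i\|\le C$ for $i\le J$. We set
$$
\mu_i(b)\,:=\,\langle\wh b\,\Phi_i,\Phi_i\rangle\,,\qquad \mu_i^n(b)\,:=\,\langle\wh b\,N_n\Phi_i,\Phi_i\rangle\,.
$$
Since $\Phi_0$ does not depend on the active variables, $\mu_0^n=0$. By Lemma \ref{lem:calc}$(ii)$, we also have $\mu_0(b)=\int b\,u^2\,\dD z+O(\eps[b])$.

The test functions used below have the form $P^ia$, $P^i\eta_3$, $P^i(\eta\vartheta_n)$ or $P^i(\vartheta_nP^{m}(\eta\vartheta_n))$, with $i,m\le J$. By Proposition \ref{prop:reg}, they belong to $\cL_8$ and satisfy $[b]\le\sigma^{-11}$. In view of \eqref{param}, each application of Lemma \ref{lem:step} or of Lemma \ref{lem:calc} then produces an error $O(\sigma^2)$. There are $O(\ell^{-d}J^3)$ such applications, so that the total error is $O(\sigma)$.

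\smallskip
\emph{Step 1: the quantum particle seldom returns.} For $b\ge0$, Lemma \ref{lem:step} and $\gamma_S^2\le1$ give
\begin{align*}
\mu_{i+1}(b)\,&\le\,\mu_i(Pb)+O(\sigma^2)\,,\\
\mu^n_{i+1}(b)\,&\le\,\mu^n_i(Pb)+\mu_i(\vartheta_nPb)+O(\sigma^2)\,.
\end{align*}
We iterate the second inequality and then the first one. For $m\le J$, this yields
$$
\mu_m^n(\eta\vartheta_n)\,\le\,\sum_{i<m}\int u^2\,P^i\big(\vartheta_n\,P^{m-i}(\eta\vartheta_n)\big)\,\dD z+O(J^2\sigma^2)\,.
$$
Hence, by \eqref{cl2},
\begin{equation}
\label{returns}
\sum_{m<J}\ \sum_{n\in\cC}\mu_m^n(\eta\vartheta_n)\,\le\,C\,\varrho\,,\qquad \varrho\,:=\,j^2J^2\,\bar p+\sigma\,.
\end{equation}

\emph{Step 2: observables of the modified evolution.} Suppose that $Pb$ is supported in $\Sigma_5$, where $\eta=1$. Then
$$
\big|(1-\gamma_S^2)\,Pb\big|\,\le\,2\,\|b\|_\infty\sum_{n\in S}\eta\,\vartheta_n\,.
$$
Since $\sum_{S\ni n}Q_S=N_n$, it follows from \eqref{step1} and Lemma \ref{lem:calc}$(i)$ that
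$$
\big|\mu_{i+1}(b)-\mu_i(Pb)\big|\,\le\,2\,\|b\|_\infty\sum_{n\in\cC}\mu_i^n(\eta\vartheta_n)+O(\sigma^2)\,.
$$
We apply this to $b=P^{J-i-1}b_0$, where $b_0$ is $a$ or $\eta_3$. Both belong to $\cL_4$, so that the support condition is satisfied. Summing over $i<J$ and using \eqref{returns}, we get
\begin{equation}
\label{obs}
\Big|\mu_J(b_0)-\int u^2\,P^Jb_0\,\dD z\Big|\,\le\,C\varrho\,.
\end{equation}

\emph{Step 3: removal of $G$.} By \eqref{energy}, $P^J\eta_3=1$ on $\supp u$. Moreover $\wh{\eta_3}\le1+C\eps$, by the argument used for \eqref{G}. Thus \eqref{obs} with $b_0=\eta_3$ shows that $\|\Phi_J\|^2\ge\|\Phi_0\|^2-C\varrho$. By \eqref{G}, we also have $(1-G)^2\le1-G^2+C\eps\ell^{-2}$, and therefore
$$
\sum_{i<J}\|(1-G)\Phi_i\|^2\,\le\,\sum_{i<J}\big(\|\Phi_i\|^2-\|\Phi_{i+1}\|^2\big)+O(\sigma)\,\le\,C\varrho\,.
$$
Since $U$ is unitary, the Cauchy--Schwarz inequality gives
$$
\big\|U^J\Phi_0-\Phi_J\big\|\,=\,\Big\|\sum_{i<J}U^{J-i}(1-G)\Phi_i\Big\|\,\le\,C\,(J\varrho)^{1/2}\,.
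$$
If $\varrho\le1$, the result follows from this bound, \eqref{EF}, and \eqref{obs} with $b_0=a$. If $\varrho>1$ there is nothing to prove, since the left-hand side is bounded.
\end{proof}

\subsection{Proof of Theorem \ref{th:gen}}
\label{sec:4.3}

It remains to remove the average over the active variables. We first show that a single scatterer has little influence. This is where it matters that the state is mixed.

\begin{lemma}
\label{lem:diff}
Under \eqref{data}, changing one active variable $\omega_n$ changes each of $F_\hbar$, $F_{\rm cl}$ and $p_J$ by at most $CJ\ell^{d-1}$.
\end{lemma}

\begin{proof}
The trajectories which avoid $B(x_n,5\ell)$ up to time $J\tau$ are unchanged. The other ones have measure $O(J\ell^{d-1})$ by \eqref{tube}. This settles the case of $F_{\rm cl}$ and $p_J$.

Let $\omega'$ differ from $\omega$ only in $\omega_n$, and write $U':=U_{\omega'}(\tau)$. Let $\zeta$ be a function of $h_{\omega'}$ with $[\zeta]\le C$, equal to $1$ on $\Sigma_2$ and supported in $\Sigma_3$. It is invariant under $\varphi_{\omega'}^t$, so that Lemma \ref{lem:calc} gives $U'^{\,i}\,\wh u=\wh\zeta\,U'^{\,i}\,\wh u+O(J\eps)$ in operator norm, for $i\le J$. The same lemma, applied to $\zeta(1-\vartheta_n^2)$, shows that
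$$
(U-U')\,\wh\zeta\,=\,(U-U')\,\big(\wh{\eta\vartheta_n}\big)^2\,\wh\zeta+O(\eps\ell^{-2})\,.
$$
By Lemma \ref{lem:calc}$(ii)$ and \eqref{tube}, the trace norm of $(\wh{\eta\vartheta_n})^2$ is at most $C\hbar^{-d}\ell^{d-1}$. Hence
$$
(U^J-U'^{\,J})\,\wh u\,=\,\sum_{i<J}U^{J-1-i}\,(U-U')\,U'^{\,i}\,\wh u\,=\,A_1+A_2\,,
$$
where $A_1$ has trace norm at most $CJ\hbar^{-d}\ell^{d-1}$ and $\|A_2\|\le CJ^2\eps\ell^{-2}$. The variation of $F_\hbar$ is
$$
(2\pi\hbar)^d\,\Tr\Big(\wh a\,(A_1+A_2)\,(U^J\wh u)^*+\wh a\,U'^{\,J}\,\wh u\,(A_1+A_2)^*\Big)\,.
$$
We bound the terms with $A_1$ by using the operator norms of $\wh a$ and $\wh u$, and those with $A_2$ by using their Hilbert--Schmidt norms. The result is $O(J\ell^{d-1}+J^2\eps\ell^{-2})=O(J\ell^{d-1})$.
\end{proof}

We use McDiarmid's inequality \cite{McD}: if $F$ is a function of independent variables, and changing the $n$-th variable changes $F$ by at most $c_n$, then $|F-\E F|>s$ has probability at most $2\exp(-2s^2/\sum c_n^2)$. Under (A3), Lemma \ref{lem:diff} gives $\sum c_n^2\le Cj^2J^2\ell^{d-1}$. Since $d\ge2$, each $F\in\{F_\hbar,F_{\rm cl},p_J\}$ satisfies
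\begin{equation}
\label{conc}
|F-\E F|\,\le\,J\,\ell^{1/4}
\end{equation}
outside a set of active variables of probability at most $2\exp(-c\,j^{-2}\ell^{-1/2})$.

\smallskip
\emph{Step 1: uniformity of \eqref{conc}.} Let $C_1$ be a large constant. The set of functions $b$ on $\cK$ with $[b]\le C_1$ has an $\ell^{1/(8d)}$-net $\cA$ for the uniform norm, with $\log\#\cA\le Cj\,\ell^{-1/4}$. Such a net is obtained by rounding the values of $b$ on a grid. We take $a$ and $u$ in $\eta_1\cA$.

We also have $|\partial_\hbar F_\hbar|\le\hbar^{-C}$. Indeed, the kernels of $\wh a$ and $\wh u$ have derivatives bounded by powers of $1/\hbar$. The derivative of the propagator is given by Duhamel's formula, in which we use
$$
\|\partial_\hbar(H_\omega/\hbar)\,U_\omega(s)\,\wh u\|_{\rm HS}\,\le\,C\hbar^{-2}\big(\|H_\omega\wh u\|_{\rm HS}+\|\wh u\|_{\rm HS}\big)\,.
$$
Hence, up to a factor $2$ in \eqref{conc}, it is enough to consider $\sigma_{j+1}^{-C}=e^{O(j^2)}$ values of $\hbar$. By a union bound, for large $j$, for any $\cC$ satisfying (A3) and any frozen variables, the following holds with probability at least $1-\ell$:
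\begin{equation}
\label{good}
\begin{gathered}
|F-\E F|\le2J\ell^{1/4}\quad\text{for all } F\in\{F_\hbar,F_{\rm cl},p_J\}\,,\\
\text{all } a,u\in\eta_1\cA\,,\quad\text{all } 1\le J\le1/\ell\,,\quad\text{and all } \hbar\in(\sigma_{j+1}^L,\sigma_j^L]\,.
\end{gathered}
\end{equation}

\emph{Step 2: choice of the scatterers.} Draw $\cC$ as in Lemma \ref{lem:thin}, independently of $\omega$. The joint probability that (A3) holds and \eqref{good} fails is at most $\ell_j$. By Markov's inequality and the Borel--Cantelli lemma, for almost every $\omega$ and all $j\ge j(\omega)$, the probability of this event with respect to $\cC$ alone is at most $1/4$.

Fix such an $\omega$, and let $T\ge1$. By \eqref{Q1} and the Cauchy--Schwarz inequality, the theorem is trivial when $\cE$ is bounded from below. We may therefore assume that $j\ge j(\omega)$ and $J_T:=\lfloor T/\tau\rfloor\le1/\ell$. By Lemma \ref{lem:thin} and Markov's inequality, there exists an admissible set $\cC$ for which \eqref{good} holds and
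$$
p_{J_T}\,\le\,C\,j^2\,T\,\cR_\omega(26\ell,2T)\,.
$$
For $1\le J\le J_T$, we then have $\bar p\le p_{J_T}+2J\ell^{1/4}$. Propositions \ref{prop:cl} and \ref{prop:q}, together with \eqref{good}, give
\begin{equation}
\label{final}
|F_\hbar-F_{\rm cl}|\,\le\,C\,j^2\,T^2\left(\cR_\omega(26\ell,2T)^{1/2}+\ell^{1/(8d)}\right)\,\le\,C\,\cE
\end{equation}
for all $a,u\in\eta_1\cA$. By Lemma \ref{lem:calc}$(i)$ and the definition of $\cA$, estimate \eqref{final} extends to all $a$ and $u$ of the form $\eta_1b$ with $[b]\le C_1$. It also holds for $J=0$, by Lemma \ref{lem:calc}$(ii)$.

\smallskip
\emph{Step 3: conclusion.} Let $a$ and $f_{\rm in}$ be as in the theorem, with $\|a\|_k=\|f_{\rm in}\|_k=1$. By \eqref{Q1} and the conservation of $\|\cdot\|_\hbar$, it suffices to treat $\rho^\hbar_{\rm in}=(2\pi\hbar)^d\Op(f_{\rm in})$. Exchanging $a$ and $f_{\rm in}$ if necessary, we may assume that $t\ge0$. Set $u_\pm:=\eta_1(f_{\rm in}\pm1)$. Since $h_\omega^{-1}(I)\subset\Sigma_1$, we have $4f_{\rm in}=u_+^2-u_-^2$, and
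$$
\nnn{\Op(a)-\wh a}+\nnn{4\Op(f_{\rm in})-\wh{u_+}^{\,2}+\wh{u_-}^{\,2}}\,\le\,C\eps\,.
$$
Write $t=J\tau+s$ with $0\le s<\tau$. By Lemma \ref{lem:calc}$(iii)$, $U_\omega(-s)\,\wh a\,U_\omega(s)=\wh{a\circ\varphi_\omega^s}+O(\eps)$ in operator norm, while $(2\pi\hbar)^d\,\wh{u_\pm}^{\,2}$ has bounded trace. The function $a\circ\varphi_\omega^s$ is still supported in $h_\omega^{-1}(I)$. We may thus apply \eqref{final} to the two pairs $(a\circ\varphi_\omega^s,u_\pm)$, and Theorem \ref{th:gen} follows by subtraction. \qed

\section{The case of negative curvature}
\label{sec:5}

In this section $\omega$ is fixed, and the constants may depend on it.

\subsection{Proof of Theorem \ref{th:main}}
\label{sec:5.1}

We only have to estimate the return term.

\begin{proposition}
\label{prop:ret}
Under \eqref{hyp:K}, we have $\cR_\omega(r,T)\le C\,T^5\,r$ for all $r>0$ and $T\ge1$.
\end{proposition}

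\begin{proof}
The metrics $g_{\omega,E}$, $E\in I'$, are conformal to $g$, uniformly equivalent to it, and bounded in $C^{k+2}$. Time is comparable to their arclength. After integrating in $x\in M$ and $E\in I'$, it is therefore enough to prove that, for each of these metrics and each $x$,
\begin{equation}
\label{loops}
\int_{S_xM}\int_0^T\min(s,1)\,\mathbf 1\big\{\dist(\exp_x(sv),x)\le r\big\}\,\dD s\,\dD v\,\le\,C\,T^5\,r^2\,.
\end{equation}
We work on the universal cover, in polar coordinates $(s,v)$ centered at a lift $\tilde x$ of $x$. The volume element is $\Theta\,\dD s\,\dD v$. Let $s_1\in(0,1]$ be such that the injectivity radius of $M$ is at least $4s_1$ for all these metrics. We claim that
\begin{equation}
\label{Theta}
|\nabla\log\Theta|\,\le\,C\,T^2\qquad\text{for } s_1\le s\le T+2\,.
\end{equation}

Let $A$ be the Hessian of the distance to $\tilde x$. By the comparison theorem, $0\le A\le C$ for $s\ge s_1$. Moreover $\partial_s\log\Theta=\operatorname{tr}A$, which proves the claim in the radial direction. Let $Y$ be the Jacobi field generated by a variation of $v$. Then $\nabla_sY=AY$, so that $|Y|$ is nondecreasing. We differentiate along $Y$ the Riccati equation $\nabla_sA+A^2+\mathrm{Riem}(\cdot,\partial_s)\partial_s=0$. With $A':=\nabla_YA$, this gives
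$$
\nabla_sA'+AA'+A'A\,=\,O(|Y|)\qquad\text{for } s\ge s_1\,.
$$
Since $A\ge0$, the Hilbert--Schmidt norm of $A'$ satisfies $\partial_s|A'|\le C|Y|$. At $s=s_1$, both $|A'|$ and $|Y\log\Theta|$ are at most $C|Y|$. Hence $|A'(s)|\le C(1+s)|Y(s)|$. Integrating $\partial_s(Y\log\Theta)=\operatorname{tr}A'$, we obtain \eqref{Theta}.

Set $r_1:=s_1T^{-2}$. If $r\ge r_1$, then \eqref{loops} is trivial, since its left-hand side is at most $CT$. Assume that $r<r_1$. The lift $\tilde x$ contributes $O(r^2)$, thanks to the weight $\min(s,1)$. Consider the other lifts $\tilde x'$ within distance $T+r$ of $\tilde x$. The balls $B(\tilde x',r_1)$ are disjoint, and by \eqref{Theta} the function $\Theta$ varies by a bounded factor on each of them. Their contribution is therefore at most
$$
\sum_{\tilde x'}\int_{B(\tilde x',r)}\frac{\dD\!\vol}{\Theta}\,\le\,C\Big(\frac r{r_1}\Big)^d\sum_{\tilde x'}\int_{B(\tilde x',r_1)}\frac{\dD\!\vol}{\Theta}\,\le\,C\Big(\frac r{r_1}\Big)^2\,(T+2)\,,
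$$
which proves \eqref{loops}.
\end{proof}

Let $\theta:=1/(32d)$ and $\ell=\ell(\hbar)$, and take $T=2\,\ell^{-\theta}$ in Theorem \ref{th:gen}. By Proposition \ref{prop:ret},
$$
\cE\,\le\,C\,|\log\ell|^2\big(\ell^{1/2-9\theta/2}+\ell^{2\theta}\big)\,\le\,C\,\ell^{\theta}\,.
$$
When $\kappa_j=\kappa$, this is Theorem \ref{th:main} with $\delta=\theta/(\kappa L)$; the values $\hbar>\sigma_{j_0}^L$ are covered by enlarging $C_\omega$. When $\kappa_j=k+3+\log j$, definition \eqref{def:l} gives $\log(1/\ell)\ge c\log(1/\hbar)/\log\log(1/\hbar)$, which is the $C^\infty$ version stated after the theorem. \qed

\subsection{Proof of Theorem \ref{th:QE}}
\label{sec:5.2}

Normalize $\|a\|_k=1$, and set $a_0:=a-\bar a\circ h_\omega$. This function is bounded in $C^k$, is supported in $h_\omega^{-1}(I)$, and has mean zero on each energy surface. On each of these surfaces, $\varphi_\omega^t$ is the geodesic flow of $g_\omega$ run at constant speed. Liverani's theorem \cite{Liv} states that the correlations of H\"older observables decay exponentially for a $C^4$ contact Anosov flow. Hence
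$$
\Big|\int(a_0\circ\varphi_\omega^t)\,a_0\,\dD z\Big|\,\le\,C\,e^{-c|t|}\,.
$$
Let $A(t):=U_\omega(-t)\Op(a_0)U_\omega(t)$. We apply Theorem \ref{th:main} with $\rho^\hbar_{\rm in}=(2\pi\hbar)^d\Op(a_0)^*$ and $f_{\rm in}=a_0$. In view of \eqref{Q2}, this gives
$$
(2\pi\hbar)^d\,\big|\Tr\big(A(t)A(s)^*\big)\big|\,\le\,C\,\big(e^{-c|t-s|}+\hbar^\delta\big)\qquad\text{for } |t-s|\le\hbar^{-\delta}\,.
$$
Let $T\le\hbar^{-\delta}$, and consider the map $\Lambda:\rho\mapsto\Tr(A(\cdot)\rho)$ from the Hilbert--Schmidt operators to $L^2(t_0,t_0+T)$. The kernel of $\Lambda\Lambda^*$ is $\Tr(A(t)A(s)^*)$. Schur's test then yields
$$
\int_{t_0}^{t_0+T}\big|\Tr\big(\Op(a_0)\rho^\hbar(t)\big)\big|^2\,\dD t\,\le\,C\,(1+T\hbar^\delta)\,\|\rho^\hbar_{\rm in}\|_\hbar^2\,.
$$
This extends to larger $T$ by splitting the interval. By \eqref{Q4}, $\nnn{\Op(a)-\bar a(H_\omega)-\Op(a_0)}\le C\hbar$. Since $\Tr(\bar a(H_\omega)\rho^\hbar(t))$ does not depend on $t$, we obtain $(i)$.

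For $(ii)$, let $m_n:=\langle\Op(a)\psi_n,\psi_n\rangle-\bar a(E_n)$ and $\mathcal V:=(2\pi\hbar)^d\sum|m_n|^2<\infty$. The operator $\rho:=(2\pi\hbar)^d\sum\overline{m_n}\,\langle\cdot,\psi_n\rangle\psi_n$ is a stationary solution to \eqref{vN}, and
$$
\|\rho\|_\hbar^2\,=\,\mathcal V\,=\,\Tr\big((\Op(a)-\bar a(H_\omega))\rho\big)\,.
$$
Letting $T\to\infty$ in $(i)$, we find $\mathcal V^2\le C\hbar^\delta\,\mathcal V$, which is $(ii)$.

For $(iii)$, we may assume that $\phi$ is real. Take $\hbar=1/\lambda$, $I=[1/4,4]$, $I'=[1/8,8]$ and $\psi_n=(1+W_\omega)^{-d/4}e_n$. Let $F\in C_c^\infty(I)$ be equal to $1$ on $[1/2,2]$, and let $a:=\phi\,(F\circ h_\omega)$. Then $\bar a=0$, and $\nnn{\Op(a)-\phi\,F(H_\omega)}\le C\hbar\|\phi\|_\infty$ by \eqref{def:Op} and \eqref{Q4}. For $\lambda\le\lambda_n\le2\lambda$, we have $\langle\phi F(H_\omega)\psi_n,\psi_n\rangle=\int\phi\,|e_n|^2\,\dD\!\vol_{g_\omega}$. Hence $(iii)$ follows from $(ii)$. \qed

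\section{Conclusion}
\label{sec:6}

For almost every Hamiltonian of the form \eqref{P} or \eqref{M} with negative curvature, the Ehrenfest time does not limit the validity of the Liouville equation for the observables of mixed states. The small scales of the Hamiltonian itself play the role usually attributed to an environment. The proof keeps the familiar structure of consistency, stability and regularity, but the regularity is that of an auxiliary Markov chain, and it does not deteriorate exponentially.

The result has limits. The exponent $\delta$ is small and decreases with the regularity of the perturbation. We have not treated pure states, or energies at which turning points occur. In the absence of \eqref{hyp:K}, we do not know whether $\cR_\omega$ is polynomially small for almost every $\omega$; by Theorem \ref{th:gen}, this purely classical question is the only remaining obstacle in our setting. Finally, it would be interesting to know whether the Hermite method of \cite{FG1,FG2} captures observables up to time $T$ with a number of modes which is polynomial in $T$.

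\appendix
\section{Proof of Proposition \ref{prop:reg}}
\label{appA}

The statement on the support follows from \eqref{energy}. For the Lipschitz bound, we may assume by regularization that $b$ is $C^1$ and supported in $\Sigma_{m+1/2}$. Fix $z\in\Sigma_{10}$, and let $n$ and $s_0$ be given by (A1). They do not depend on the active variables. For any value of the latter, set
$$
z(s)=(x(s),\xi(s)):=\varphi_\omega^s(z)\,,\qquad z':=z(\tau)\,,\qquad B:=\frac{\partial z'}{\partial\omega_n}\,,
$$
and denote the columns of $B$ by $B_\alpha$. Let $\mathbf n$ be the gradient of $h_\omega$ at $z'$, so that $c\le|\mathbf n|\le C$. We first prove that
\begin{equation}
\label{control}
B^*\mathbf n\,=\,0\,,\qquad |B^*\mathbf t|\,\ge\,c\,\sigma\ell\,|\mathbf t|\quad\text{for all } \mathbf t\perp\mathbf n\,.
\end{equation}

Let $\Omega$ be the symplectic form, and let $Y(s)$ be a solution to the linearized Hamiltonian system along $z(s)$. Since the flow preserves $\Omega$, the variation of constants formula gives
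\begin{equation}
\label{var}
\Omega\big(B_\alpha,Y(\tau)\big)\,=\,\pm\,\sigma\,\mathcal I_\alpha(Y)\,,\qquad \mathcal I_\alpha(Y)\,:=\,\int_0^\tau\dD(w_{j,n,\alpha}\,q)\big(Y(s)\big)\,\dD s\,.
\end{equation}
By \eqref{speed}, the integrand is supported in $|s-s_0|\le C\ell$. For $Y=X_\omega$ it is a total derivative, so that $\mathcal I_\alpha(X_\omega)=0$. The isomorphism $\mathbf t\mapsto Y(\tau)$ defined by $\langle\cdot,\mathbf t\rangle=\Omega(\cdot,Y(\tau))$ is bounded, has a bounded inverse, and maps $\mathbf n$ to $\pm X_\omega$. This proves that $B^*\mathbf n=0$.

For the lower bound, we use normal coordinates centered at $x_n$. Let $e:=x(s_0)/\ell$ and $v:=\dot x(s_0)$, so that $|e|\le5/2$ and $c\le|v|\le C$. Let $y(s)$ be the position component of $Y(s)$. Subtracting a multiple of $X_\omega$ from $Y$, we may assume that $y_0:=y(s_0)$ is orthogonal to $v$. Write
$$
\ell\,\dot y(s_0)\,=\,y_1+\beta\,v\quad\text{with } y_1\perp v\,,\qquad \mathsf N\,:=\,|y_0|+|y_1|+|\beta|\,.
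$$
The vector $Y(s_0)$ is determined by $y(s_0)$ and $\dot y(s_0)$, so that $\mathsf N\ge c\,\ell\,|Y(\tau)|$. It is thus enough to show that $\max_\alpha|\mathcal I_\alpha(Y)|\ge c\,\mathsf N$. For $s=s_0+\ell t$ with $|t|\le C$, Taylor's formula gives
\begin{gather*}
x(s)/\ell=e+tv+O(\ell)\,,\qquad y(s)=y_0+t\,(y_1+\beta v)+O(\ell\,\mathsf N)\,,\\
q(z(s))=q_0+O(\ell)\,,\qquad \ell\,\dD q\big(Y(s)\big)=\mathsf m\,q_0\,\beta+O(\ell\,\mathsf N)\,.
\end{gather*}
Here $q_0:=q(z(s_0))\ge c$. In case \eqref{P} we have $\mathsf m=0$. In case \eqref{M} we have $\mathsf m=2$, because $q=|\dot x|_g^2/(2(1+W_\omega)^2)$. We insert these expansions in \eqref{var}, and use $\int t\,v\cdot\nabla\chi_\alpha(e+tv)\,\dD t=-\int\chi_\alpha(e+tv)\,\dD t$. We find that $\mathcal I_\alpha(Y)=q_0\,\mathcal J(\chi_\alpha)+O(\ell\,\mathsf N)$, where
$$
\mathcal J(\phi)\,:=\,\int_\R\Big(\nabla\phi(e+tv)\cdot(y_0+t\,y_1)+(\mathsf m-1)\,\beta\,\phi(e+tv)\Big)\,\dD t\,.
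$$
Suppose that $\mathcal J(\chi_\alpha)=0$ for all $|\alpha|\le2$. The quadratic polynomial
$$
\mathsf p(x)\,:=\,(x-e)\cdot y_0+\frac{(x-e)\cdot v}{|v|^2}\;(x-e)\cdot y_1
$$
vanishes at $e+tv$, and its gradient at this point is $y_0+ty_1$. Therefore
$$
0\,=\,\mathcal J(\mathsf p\,\chi)\,=\,\int_\R\chi(e+tv)\,|y_0+t\,y_1|^2\,\dD t\,,
$$
so that $y_0=y_1=0$. Then $\mathcal J(\chi)=0$ forces $\beta=0$, since $\mathsf m\ne1$. As $(e,v)$ ranges over a compact set, we conclude that $\max_\alpha|\mathcal J(\chi_\alpha)|\ge c\,\mathsf N$ in general. For small $\ell$, this proves \eqref{control}.

We can now integrate by parts. Consider the vector field $\mathsf Z:=(\xi\cdot\partial_\xi h_*)^{-1}\,\xi\cdot\partial_\xi$, which is bounded near $\Sigma_{10}$ and satisfies $\mathsf Zh_\omega=1+O(\sigma)$. Let $\mathbf v$ be a tangent vector at $z$, with $|\mathbf v|\le C$, which does not depend on the active variables. By conservation of energy,
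$$
D\varphi_\omega^\tau(z)\,\mathbf v\,=\,\lambda\,\mathsf Z(z')+\mathbf t\,,\qquad \lambda\,:=\,\frac{\dD h_\omega(z)\,\mathbf v}{\mathsf Zh_\omega(z')}\,,\qquad \mathbf t\perp\mathbf n\,.
$$
By \eqref{control}, the operator $\Gamma:=BB^*+\mathbf n\otimes\mathbf n$ satisfies $\Gamma\ge c(\sigma\ell)^2$, and $\mathbf w:=B^*\Gamma^{-1}\mathbf t$ solves $B\mathbf w=\mathbf t$. The map $(z,\omega_n)\mapsto z'$ is bounded in $C^2$, so that
$$
|\mathbf w|+|\partial_{\omega_n}\mathbf w|\,\le\,C\,(\sigma\ell)^{-4}\,.
$$
Since $\dD b(z')\,\mathbf t=\mathbf w\cdot\partial_{\omega_n}\big(b(z')\big)$, and since $\omega_n$ has a compactly supported $C^1$ density, an integration by parts in $\omega_n$ gives
$$
\big|\dD(Pb)(z)\,\mathbf v-\E\big[\lambda\,(\mathsf Zb)(z')\big]\big|\,\le\,C\,(\sigma\ell)^{-4}\,\|b\|_\infty\,.
$$
We always have $|\lambda|\le C$, and $\lambda=1+O(\sigma)$ when $\mathbf v=\mathsf Z(z)$. Hence
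\begin{align*}
\|\mathsf Z\,Pb\|_\infty\,&\le\,(1+C\sigma)\,\|\mathsf Zb\|_\infty+C\,(\sigma\ell)^{-4}\,\|b\|_\infty\,,\\
\Lip(Pb)\,&\le\,C\,\|\mathsf Zb\|_\infty+C\,(\sigma\ell)^{-4}\,\|b\|_\infty\,.
\end{align*}
The operator $P$ does not increase the uniform norm, and $(1+C\sigma)^{1/\ell}\le2$. We iterate the first inequality $i-1$ times and then apply the second one. For $1\le i\le1/\ell$, this gives
$$
[P^ib]\,\le\,C\,i\,(\sigma\ell)^{-4}\,[b]\,\le\,\sigma^{-5}\,[b]\,,
$$
where the last inequality follows from \eqref{param} for large $j$. \qed

\end{document}
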